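\documentclass{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eop}{\ \hfill $\Box$}
\numberwithin{equation}{section}

\newcommand{\aaa}{{\mathbb A}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\gu}{{\mathfrak u}}
\newcommand{\st}{{\rm st}}

\begin{document}

\title[A Plancherel formula over number fields]{Destabilizing modifications and a Plancherel formula for automorphic forms over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a number field. The Fourier coefficients of an automorphic form on $G$ are indexed by systems of Hodge bundles in the sense of Arakelov geometry. Modifying the unstable ones leads to an orthogonal decomposition of the whole automorphic $L^2$-space, in which Arthur's truncation operator is the projection onto the stable terms. In particular, the squared Petersson norm of any cusp form, generic or not, is the integral of the squared moduli of its coefficients over the stable systems of Hodge bundles. With respect to this measure the mean energy of the Higgs field is at most the Laplace eigenvalue, uniformly in the group, the field and the level.
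\end{abstract}

\maketitle

\section{Introduction} \label{sec-introduction}

Suppose $f=\sum_{n\neq 0}a_n(y)e^{2\pi i n\xi}$ is a Maass cusp form for $SL_2(\zz)$. A point $\xi+iy$ of the usual fundamental domain ${\mathcal F}$ is a euclidean lattice $V$ of rank two, that is to say a vector bundle on the compactification of ${\rm Spec}\,\zz$. It is semistable when $y\leq 1$. Cutting ${\mathcal F}$ at this height gives
\begin{equation}
\label{ranktwo}
\|f\|^2=\int_{{\mathcal F},\; y<1}|f|^2\,\frac{d\xi\, dy}{y^2}
+\sum_{n\neq 0}\int_1^{\infty}|a_n(y)|^2\,\frac{dy}{y^2}.
\end{equation}
For $y>1$ there is a destabilizing sublattice $L\subset V$, and the integer $n$ may be viewed as a map $\theta:L\rightarrow V/L$. The pair $(L\oplus V/L,\theta)$ is a system of Hodge bundles, which is stable exactly when $n\neq 0$ and $y>1$. The first term accounts for the stable systems $(V,0)$. So the right side of \eqref{ranktwo} is an integral over all stable systems of Hodge bundles.

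On a complex curve, Simpson \cite{Simpson} attached a semistable system of Hodge bundles to any vector bundle with connection, by repeatedly modifying a filtration along a destabilizing subobject. These systems parametrize the lagrangian leaves of a partition of the de Rham moduli space, going from the semistable bundles at one end to the opers at the other. He suggested in \cite[\S 7.2]{Simpson} that the space of leaves could take the place of the stack of all bundles in the geometric Langlands correspondence. Formula \eqref{ranktwo} makes just this replacement in the oldest case of the classical theory.

The purpose of this paper is to show that it can be made for every connected reductive group $G$ over every number field $F$. To a system of Hodge bundles $s$ we attach a Fourier coefficient $f_s$ along a unipotent subgroup, a stabilizer $\Gamma_s\subset G(F)$, and the set $\Omega_s^{\st}$ of adelic points at which $s$ is stable. Then every cusp form satisfies
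\begin{equation}
\label{parseval}
\int_{G(F)\backslash G(\aaa)^1}|f|^2=\sum_{s\bmod G(F)}\ \int_{\Gamma_s\backslash\Omega_s^{\st}}|f_s|^2 .
\end{equation}
One term is the integral of $|f|^2$ over the stable bundles. The opers contribute the Whittaker coefficients, and the terms in between belong to the smaller nilpotent orbits. There are no cross terms, although the unipotent groups involved do not commute with each other, nor preserve the Harder-Narasimhan strata.

Our main Theorem \ref{plancherel} is more precise. It gives a family of explicit unitary decompositions of all of $L^2(G(F)\backslash G(\aaa)^1)$, with a pointwise inversion formula, depending on a time $0\leq t\leq\infty$. At $t=0$ the decomposition is trivial, and as $t$ grows the unstable terms undergo a continuous version of Simpson's modification. Theorem \ref{truncated} identifies the stable part of the limit with the image of Arthur's truncation operator. We deduce in \S \ref{sec-truncation} that \eqref{parseval} extends to truncated Eisenstein series, and that under a local condition at one place the stable coefficients of a cusp form may be prescribed at will. After some examples in \S \ref{sec-strata}, we bound the archimedean energy of the Higgs field in \S \ref{sec-energy}.

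For $GL_n$, Piatetski-Shapiro and Shalika \cite{PS} \cite{Shalika} recover a cusp form from its Whittaker coefficient. For general $G$ this coefficient can vanish. Gourevitch, Gustafsson, Kleinschmidt, Persson and Sahi \cite{GGKPS} give an algorithm which recovers a form by sums and integral transforms of other coefficients. It is built on root exchange \cite{GRS} and on the idea of deforming the grading \cite{GGS}, which we also use. The point here is that Arakelov stability \cite{Stuhler} \cite{Grayson} selects a collection of coefficients which is at once complete and orthogonal. The relation between stability and truncation is developed in \cite{Weng} \cite{Chaudouard}. Over function fields, the trace formula shows that cusp forms are counted by Higgs bundles \cite{Yu1} \cite{Yu2}, which was a further reason to look for \eqref{parseval}.

\section{Arithmetic systems of Hodge bundles}
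\label{sec-systems}

Let $F$ be a number field with ring of adeles $\aaa$, and fix a nontrivial character $\psi$ of $\aaa/F$. Let $G$ be a connected reductive group over $F$. All algebraic subgroups are defined over $F$. Write $Y:=G(\aaa)^1$ for the common kernel of the absolute values of the $F$-rational characters, fix a Haar measure on it, and put $L^2:=L^2(G(F)\backslash Y)$. For a unipotent group $U$, the compact quotient $[U]:=U(F)\backslash U(\aaa)$ is given total mass one. A function is {\em smooth} if it is ${\mathcal C}^{\infty}$ at the infinite places and right invariant under an open compact subgroup at the finite ones.

As in \cite{Arthur1}, choose a maximal split torus $S$, a minimal parabolic subgroup $P_0=M_0N_0$ containing it, and a maximal compact subgroup $K=\prod K_v$ with $G(\aaa)=P_0(\aaa)K$. Let $\ga$ be the space of real cocharacters of $S$ modulo the central ones, with a scalar product invariant under the Weyl group. Let $H:G(\aaa)\rightarrow\ga$ be the logarithmic Iwasawa projection. The unipotent radical of a parabolic subgroup $P$ is denoted $N_P$, and the letter $Q$ is reserved for maximal proper parabolic subgroups.

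Filtrations are points of the vectorial Tits building $\Bb$. Each $Q$ gives a vector $\varpi_Q$, and $\Bb$ is the union over all $P$ of the {\em cones}
$$
\Big\{\, x=\sum_{Q\supset P}c_Q\varpi_Q,\;\;\; c_Q\geq 0\,\Big\} .
$$
Let $P_x$ be the intersection of those $Q$ for which $c_Q>0$. The cones of the parabolic subgroups containing a given maximal split torus make up an apartment. The apartment of $S$ is $\ga$, with the $\varpi_Q$ for $Q\supset P_0$ as the basis dual to the simple roots. These basis vectors have nonnegative scalar products. The group $G(F)$ acts on $\Bb$ by isometries, and any two points lie in a common apartment, where they are joined by a segment.

We think of $g\in Y$ as an Arakelov principal bundle. Given a parameter $T\in\ga$, define the {\em degree} of a filtration by
$$
D_g(\gamma x):=\langle x,H(\gamma^{-1}g)-T\rangle
\qquad\mbox{for $x\in\ga$ dominant and $\gamma\in G(F)$.}
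$$
This is well defined by the product formula. Call $Q$ {\em destabilizing} at $g$ if $D_g(\varpi_Q)>0$. We need three standard facts of reduction theory.

\begin{itemize}
\item[(D1)] $D_{\gamma g}(\gamma x)=D_g(x)$ for $\gamma\in G(F)$. On the cone of $P$, the function $D_g$ is linear and $D_{ug}=D_g$ for $u\in N_P(\aaa)$.
\item[(D2)] As $g$ runs over a compact set, only finitely many $Q$ are destabilizing.
\item[(D3)] If $T$ is far enough inside the dominant chamber, then every $D_g$ is concave on each apartment. If $G$ is split and $K$ is the standard maximal compact subgroup, this holds for all dominant $T$, including $T=0$.
\end{itemize}

The first follows from the definition. The second is Northcott's theorem on $G/Q$, see \cite[Lemma 5.1]{Arthur1}. For the third it suffices, by (D1), to look at the wall of a simple root $\alpha$. Let $w\in G(F)$ represent the reflection and write $g=mnk$ with $m\in M_0(\aaa)$, $n\in N_0(\aaa)$, $k\in K$. Then $H(w^{-1}n)=h\alpha^{\vee}$ where $h$ is bounded above independently of $n$, and $h\leq 0$ in the standard split case (see \cite[\S 3.3]{LW}). The gradient of $D_g$ on the positive side of the wall, minus the gradient on the negative side, is $(h-\alpha(T))\alpha^{\vee}$. So $D_g$ is concave once $\alpha(T)$ is at least this bound for every simple $\alpha$.

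From now on fix any $T$ for which the $D_g$ are concave.

For $x\in\Bb$, use the roots of an apartment containing $x$ to define
$$
\gu_x:=\bigoplus_{\alpha(x)\geq 1}{\mathfrak g}_{\alpha},\qquad
\gu_x^+:=\bigoplus_{\alpha(x)>1}{\mathfrak g}_{\alpha}.
$$
These nilpotent Lie algebras over $F$ are normalized by $P_x$, so they don't depend on the apartment, and $[\gu_x,\gu_x]\subset\gu_x^+$. Let $U_x^+\subset U_x\subset N_{P_x}$ be the corresponding groups.

The hyperplanes $\alpha=0$ and $\alpha=1$ cut each apartment into relatively open convex {\em facets}. There are finitely many in each cone. The objects just defined are constant along a facet $\sigma$ and will be written $P_{\sigma}$, $\gu_{\sigma}$, and so on. Write $\sigma\leq\tau$ if $\sigma\subset\overline{\tau}$. Inside an apartment, this means that every strict inequality $\alpha\gtrless 0$ or $\alpha\gtrless 1$ valid on $\sigma$ is valid on $\tau$. In that case
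\begin{equation}
\label{chain}
\gu_{\sigma}^+\subset\gu_{\tau}^+\subset\gu_{\tau}\subset\gu_{\sigma},\qquad N_{P_{\sigma}}\subset N_{P_{\tau}}.
\end{equation}
All points close enough to a given $x\in\sigma$ lie in facets $\tau\geq\sigma$.

\begin{definition}
A {\em system of Hodge bundles}, or just a {\em system}, is a pair $s=(\sigma,\theta)$ where $\sigma$ is a facet and $\theta:\gu_{\sigma}\rightarrow F$ is a linear form vanishing on $\gu_{\sigma}^+$. If $\tau\geq\sigma$ and $\theta$ vanishes on $\gu_{\tau}^+$, then $(\tau,\theta|_{\gu_{\tau}})$ is called a {\em modification} of $s$. Let $C(s)\subset\Bb$ be the union of these facets $\tau$.
\end{definition}

By duality, $\theta$ is an element of degree $-1$ in the associated-graded of ${\mathfrak g}$. Thus $s$ is the generic fiber of a graded Higgs bundle, and a point $g\in Y$ supplies the integral structure and the metrics. In \S \ref{lattices} we check that for $GL_n$ the directions in $C(s)$ are given by the $\theta$-invariant subobjects, and that the following notion of stability is the usual one.

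\begin{definition}
The system $s=(\sigma,\theta)$ is {\em stable} at $g$ if $\sigma$ is a single point $x$, and $D_g(y)<D_g(x)$ for all other $y\in C(s)$. For $0\leq t<\infty$ it is {\em $t$-critical} at $g$ if the function
$$
\phi_t(y):=tD_g(y)-\tfrac12|y|^2
$$
attains its maximum over $C(s)$ at a point of $\sigma$. It is {\em $\infty$-critical} if it is $t$-critical for all large $t$.
\end{definition}

Functions like $\phi_t$ are familiar from the theory of instability \cite{Kempf} \cite{Cornut}. Maximizing $\phi_1$ over the whole building would give the Harder-Narasimhan filtration.

Let $\Omega_s^t$ and $\Omega_s^{\st}$ be the sets of $g\in Y$ at which $s$ is $t$-critical, respectively stable. They are Borel sets, since there are countably many facets and $D_g$ depends continuously on $g$. Let $\Gamma_s\subset G(F)$ be the stabilizer of $s$. It contains $U_{\sigma}(F)$ and normalizes $U_{\sigma}$. By (D1) and \eqref{chain}, both sets are left invariant under $\Gamma_sU_{\sigma}(\aaa)$.

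The formula $\psi_{\theta}(\exp X):=\psi(\theta(X))$ defines a character of $U_{\sigma}(\aaa)$. The {\em Fourier coefficient} of a function $f$ on $G(F)\backslash Y$ is
$$
f_s(g):=\int_{[U_{\sigma}]}f(ug)\overline{\psi_{\theta}(u)}\,du .
$$
Note that $f_{\gamma s}(\gamma g)=f_s(g)$. Let $\Hh_s^t$ be the Hilbert space of $\varphi\in L^2(\Gamma_s\backslash Y)$ which vanish outside $\Omega_s^t$ and satisfy $\varphi(ug)=\psi_{\theta}(u)\varphi(g)$ for $u\in U_{\sigma}(\aaa)$. Define $\Hh_s^{\st}$ in the same way.

\begin{theorem}
\label{plancherel}
Suppose $G$ is a connected reductive group over a number field, and $0\leq t\leq\infty$.

\noindent
{\rm (1)} For every smooth function $f$ on $G(F)\backslash Y$ and every $g\in Y$, we have the absolutely convergent expansion
$$
f(g)=\sum_{s\ \text{$t$-critical at }g}f_s(g).
$$

\noindent
{\rm (2)} The map $f\mapsto(f_s|_{\Omega_s^t})_s$ is a $K$-equivariant unitary isomorphism
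$$
L^2\;\stackrel{\cong}{\longrightarrow}\;\widehat{\bigoplus_{s\bmod G(F)}}\;\Hh_s^t .
$$
\end{theorem}

Part (1) is proved in \S \ref{sec-construction} and part (2) in \S \ref{sec-orthogonality}.

Write $f_P(g):=\int_{[N_P]}f(ng)\,dn$ for the constant term. Let $L^2_T\subset L^2$ be the closed subspace of {\em truncated} functions: those such that, for each $Q$, we have $f_Q(g)=0$ for almost all $g$ at which $Q$ is destabilizing. It contains all cusp forms.

\begin{theorem}
\label{truncated}
The map $f\mapsto(f_s|_{\Omega_s^{\st}})_s$ is a unitary isomorphism
$$
L^2_T\;\stackrel{\cong}{\longrightarrow}\;\widehat{\bigoplus_{s\bmod G(F)}}\;\Hh_s^{\st},
$$
and it vanishes on the orthogonal complement of $L^2_T$. In particular \eqref{parseval} holds for every cusp form.
\end{theorem}

This will be proved in \S \ref{sec-truncation}.

\section{Construction of the expansion}
\label{sec-construction}

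Fix a smooth function $f$ and a point $g$, and write $D=D_g$. We will follow the set of critical systems as $t$ increases, and check that the sum of their coefficients never changes. The only analytic input is the effect of a single modification.

\begin{lemma}
\label{exchange}
For each facet $\sigma$ the series $\sum_{\theta}f_{(\sigma,\theta)}(g)$ converges absolutely. If $(\tau,\eta)$ is a system and $\sigma\leq\tau$, then
$$
f_{(\tau,\eta)}(g)=\sum_{\theta|_{\gu_{\tau}}=\eta}f_{(\sigma,\theta)}(g).
$$
\end{lemma}
\begin{proof}
The function $u\mapsto\int_{[U_{\sigma}^+]}f(u'ug)\,du'$ lives on the compact abelian group $[U_{\sigma}/U_{\sigma}^+]$, and comes from a ${\mathcal C}^{\infty}$ function on a quotient which is a real torus. It is therefore the sum of its absolutely convergent Fourier series $\sum_{\theta}f_{(\sigma,\theta)}(g)\psi_{\theta}(u)$. In view of \eqref{chain}, we may integrate this against $\overline{\psi_{\eta}}$ over $[U_{\tau}]$ to get the formula.
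\end{proof}

\begin{lemma}
\label{convex}
The set $C(s)$ is convex. For finite $t$, a modification $s'=(\tau,\eta)$ of $s$ is $t$-critical if and only if $\phi_t$ attains its maximum over $C(s)$ at a point of $\tau$. In particular $s$ has at most one $t$-critical modification.
\end{lemma}
\begin{proof}
Let $s=(\sigma,\theta)$ and $y,z\in C(s)$. An apartment containing $y$ and $z$ also contains $\sigma$. A point $w$ of the segment $[y,z]$ satisfies the strict inequalities valid on $\sigma$, because $y$ and $z$ do. If $\alpha(w)>1$ then $\alpha(y)>1$ or $\alpha(z)>1$. Hence $\gu_w^+\subset\gu_y^++\gu_z^+$ is killed by $\theta$, and $w\in C(s)$.

The set $C(s')$ consists of the facets of $C(s)$ which are $\geq\tau$, so it coincides with $C(s)$ near any point of $\tau$. By (D3), $\phi_t$ is strictly concave on segments. A local maximum on a convex set is therefore the unique global maximum, which gives the other two statements.
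\end{proof}

Let $\Bb^+\subset\Bb$ be the set of points $\sum c_Q\varpi_Q$ involving only destabilizing $Q$. By (D2) it is a finite union of cones, so it has finitely many facets.

\begin{lemma}
\label{finite}
Let $s=(\sigma,\theta)$ be a system and $0\leq t<\infty$.

\noindent
{\rm (a)} If $s$ is $t$-critical then $\sigma\subset\Bb^+$. The only $0$-critical system is $(\{0\},0)$.

\noindent
{\rm (b)} If $\sigma\subset\Bb^+$ and some $x\in\sigma$ is a local maximum of $\phi_t$ on $C(s)\cap\Bb^+$, then $x$ is the maximum on $C(s)$.
\end{lemma}
\begin{proof}
The roots which are positive at some point of a cone are nonnegative on the whole cone. So decreasing the coordinates $c_Q$ of a point can only shrink $\gu^+$.

(a) Let $x\in\sigma$ be the maximum, and suppose $Q$ occurs in $x$. For small $\epsilon>0$ the point $x-\epsilon\varpi_Q$ lies in $C(s)$ by the preceding remark. Differentiating in $\epsilon$ gives
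$$
tD(\varpi_Q)\geq\langle x,\varpi_Q\rangle>0 .
$$
Thus $t>0$ and $Q$ is destabilizing.

(b) Let $r:\Bb\rightarrow\Bb^+$ be the map which erases the coordinates $c_Q$ with $D(\varpi_Q)\leq 0$. It is linear on each cone and fixes $x$. We have $D(ry)\geq D(y)$ and $|ry|\leq|y|$, so $\phi_t(ry)\geq\phi_t(y)$. Suppose $\phi_t(y)>\phi_t(x)$ for some $y\in C(s)$. By concavity we may slide $y$ along the segment until it is as close to $x$ as we like. Then $ry$ is close to $x$, and $\gu_{ry}^+\subset\gu_y^+$, so $ry\in C(s)\cap\Bb^+$. This contradicts the hypothesis.
\end{proof}

On a facet $\sigma$ the function $D$ is affine. Extend it affinely to the affine span of $\sigma$. The maximum of $\phi_t$ on that span is at a point
\begin{equation}
\label{path}
x_{\sigma}(t)=a_{\sigma}+t\,v_{\sigma},
\end{equation}
where $a_{\sigma}$ is the point nearest to the origin and $v_{\sigma}$ is the gradient of $D|_{\sigma}$. By Lemma \ref{finite}, a system $(\sigma,\theta)$ is $t$-critical exactly when $\sigma\subset\Bb^+$, when $x_{\sigma}(t)\in\sigma$, and when $\phi_t\leq\phi_t(x_{\sigma}(t))$ on each facet $\tau\geq\sigma$ of $\Bb^+$ such that $\theta(\gu_{\tau}^+)=0$. Altogether this involves only finitely many conditions on $t$, indexed by facets and pairs of facets of $\Bb^+$, and each is semialgebraic. So there are times
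$$
0=t_0<t_1<\cdots<t_m
$$
such that the set of critical systems is constant on each of the open intervals $I$ into which they divide $(0,\infty)$. We speak of {\em $I$-critical} systems. For $I=(t_m,\infty)$ these are the $\infty$-critical ones.

\begin{lemma}
\label{wall}
Suppose $t_j$ is an endpoint of $I$.

\noindent
{\rm (a)} Let $(\tau,\eta)$ be $I$-critical and let $\sigma\leq\tau$ be the facet containing $x_{\tau}(t_j)$. Then every system $(\sigma,\theta)$ with $\theta|_{\gu_{\tau}}=\eta$ is $t_j$-critical.

\noindent
{\rm (b)} Every $t_j$-critical system arises in this way from exactly one $(\tau,\eta)$.
\end{lemma}
\begin{proof}
(a) For $t\in I$, Lemma \ref{convex} says that $x_{\tau}(t)$ maximizes $\phi_t$ on $C(\sigma,\theta)$. Let $t$ tend to $t_j$.

(b) Let $s=(\sigma,\theta)$ be $t_j$-critical, with maximum at $x\in\sigma$. Choose $\epsilon>0$ such that all points within $\epsilon$ of $x$ lie in facets $\geq\sigma$, and let $Z$ be the set of points of $C(s)\cap\Bb^+$ at distance $\leq\epsilon$ from $x$. Since $\gu^+$ can only shrink on the boundary of a facet, $Z$ is the intersection of the closed ball with finitely many closures of facets. So it is compact.

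Let $y_t$ maximize $\phi_t$ on $Z$. As $x$ is the unique maximum of $\phi_{t_j}$, we have $y_t\rightarrow x$ when $t\rightarrow t_j$. For $t\in I$ close to $t_j$, the point $y_t$ is then a local maximum of $\phi_t$ on $C(s)\cap\Bb^+$. Let $(\tau,\eta)$ be the modification of $s$ on the facet of $y_t$. It is $t$-critical by Lemma \ref{finite}(b), hence $I$-critical. By Lemma \ref{convex} it is the only $I$-critical modification of $s$, so it doesn't depend on $t$. Finally $y_t=x_{\tau}(t)$, whence $x_{\tau}(t_j)=x\in\sigma$.
\end{proof}

\noindent
{\em Proof of Theorem \ref{plancherel}(1).}
Let $\Sigma(t)$ be the sum of the $f_s(g)$ over the $t$-critical systems. Only the finitely many facets of $\Bb^+$ occur, so the sum converges absolutely by Lemma \ref{exchange}. By Lemma \ref{finite}(a), $\Sigma(0)=f(g)$. Let $t\in I$ and let $t_j$ be an endpoint of $I$. Expand each term $f_{(\tau,\eta)}(g)$ of $\Sigma(t)$ by Lemma \ref{exchange}, using the facet $\sigma$ which contains $x_{\tau}(t_j)$. According to Lemma \ref{wall} we obtain each term of $\Sigma(t_j)$ exactly once. Thus $\Sigma$ is constant on $[0,\infty]$.
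\eop

\section{Orthogonality}
\label{sec-orthogonality}

On a curve, a gr-stable filtration is unique up to a shift \cite[Proposition 4.3]{Simpson}. The corresponding fact here is what makes the cross terms vanish. The argument is modeled on the way in which Moy and Prasad compare two minimal $K$-types of a $p$-adic group \cite{MoyPrasad}.

Say that two systems $(\sigma,\theta)$ and $(\sigma',\theta')$ {\em agree} if $\theta=\theta'$ on $\gu_{\sigma}\cap\gu_{\sigma'}$.

\begin{lemma}
\label{unique}
Suppose $s=(\sigma,\theta)$ and $s'=(\sigma',\theta')$ agree. For any $x\in\sigma$ and $x'\in\sigma'$, the points of $[x,x']$ close to $x$ lie in $C(s)$. If $s$ and $s'$ are both $t$-critical at the same point $g$, then $s=s'$.
\end{lemma}
\begin{proof}
Work in an apartment containing $x$ and $x'$, and let $y\in[x,x']$ be close to $x$. Suppose $\alpha(y)>1$. Either $\alpha(x)>1$, and $\theta$ kills ${\mathfrak g}_{\alpha}$ by definition. Or else $\alpha(x)=1$ and $\alpha(x')>1$, in which case ${\mathfrak g}_{\alpha}\subset\gu_{\sigma}\cap\gu_{\sigma'}^+$ and $\theta=\theta'=0$ on it. So $y\in C(s)$.

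For the second statement we may suppose $t$ finite, and take $x,x'$ to be the two maxima. The strictly concave function $\phi_t$ on $[x,x']$ has a local maximum at each end. Therefore $x=x'$, so $\sigma=\sigma'$, and agreement means $\theta=\theta'$.
\end{proof}

Fix $t$. Call $\varphi\in\Hh_s^t$ a {\em test vector} if it is bounded and has compact support modulo $\Gamma_s$. Test vectors are dense. For each conjugate $s_1=\gamma s$ put $\varphi^{s_1}(g):=\varphi(\gamma^{-1}g)$, an element of $\Hh_{s_1}^t$, and form the Poincar\'e series
$$
\Pp_s\varphi:=\sum_{s_1\in G(F)s}\varphi^{s_1}.
$$
As $G(F)$ is discrete, the number of nonzero terms at a point is bounded. So $\Pp_s\varphi$ is a bounded function of compact support on $G(F)\backslash Y$. Unfolding the sum, then integrating over $\Gamma_s\backslash\Gamma_sU_{\sigma}(\aaa)=[U_{\sigma}]$, gives
\begin{equation}
\label{adjoint}
\langle f,\Pp_s\varphi\rangle=\int_{\Gamma_s\backslash Y}f_s\,\overline{\varphi}\qquad\mbox{for }f\in L^2 .
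\end{equation}

\begin{lemma}
\label{unfold}
Let $\varphi\in\Hh_s^t$ be a test vector and $s'=(\sigma',\theta')$ any system. Then $(\Pp_s\varphi)_{s'}(g)$ is a sum of contributions from the $U_{\sigma'}(F)$-orbits in $G(F)s$. The orbit of $s_1$ contributes zero unless $s_1$ agrees with $s'$ and is $t$-critical at some point of $U_{\sigma'}(\aaa)g$. If $s=s'$, the orbit $\{s\}$ contributes $\varphi(g)$.
\end{lemma}
\begin{proof}
Write $s_1=(\sigma_1,\theta_1)$ and $\Delta:=\Gamma_{s_1}\cap U_{\sigma'}(F)$. The contribution of the orbit is
$$
\int_{\Delta\backslash U_{\sigma'}(\aaa)}\varphi^{s_1}(ug)\overline{\psi_{\theta'}(u)}\,du .
$$
This gives the last assertion, and the integrand is zero unless $s_1$ is $t$-critical at $ug$. Now let $W:=U_{\sigma_1}\cap U_{\sigma'}$. The group $\Delta$ normalizes $W$ and contains $W(F)$. So $\Delta W(\aaa)$ is a closed subgroup of $U_{\sigma'}(\aaa)$, unimodular because it is nilpotent, and $\Delta\backslash\Delta W(\aaa)=[W]$. Integrating first over this quotient produces the factor $\int_{[W]}\psi_{\theta_1}\overline{\psi_{\theta'}}$. It vanishes unless $s_1$ and $s'$ agree.
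\end{proof}

\noindent
{\em Proof of Theorem \ref{plancherel}(2).}
Let $s,s'$ belong to a set of representatives for the countably many $G(F)$-orbits of systems. Let $\varphi\in\Hh_s^t$ be a test vector and $g\in\Omega_{s'}^t$. The system $s'$ is $t$-critical on all of $U_{\sigma'}(\aaa)g$. By Lemmas \ref{unfold} and \ref{unique}, only $s_1=s'$ can contribute to $(\Pp_s\varphi)_{s'}(g)$. This coefficient is therefore $\varphi(g)$ if $s=s'$, and zero otherwise. It follows from \eqref{adjoint} that the $\Pp_s$ extend to isometries with mutually orthogonal images, and that the adjoint of $\Pp_s$ is $f\mapsto f_s|_{\Omega_s^t}$.

Let $\Pi$ be the projection onto the closed span of these images. It remains to show that $\Pi f=f$ when $f$ is smooth with compact support. For each representative $s$, choose an increasing exhaustion of $Y$ by sets $Z_{s,n}$ which are left invariant under $\Gamma_sU_{\sigma}(\aaa)$ and compact modulo $\Gamma_s$. Arrange that for each $n$ only finitely many of them are nonempty. The functions
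\begin{equation}
\label{partial}
\sum_s\Pp_s\big(f_s|_{\Omega_s^t\cap Z_{s,n}}\big)
\end{equation}
converge to $\Pi f$ in $L^2$. On the other hand, their values at any point $g$ are partial sums exhausting the absolutely convergent series of part (1). So they converge pointwise to $f$, and $\Pi f=f$.

Equivariance holds because $D_{gk}=D_g$ for $k\in K$.
\eop

\section{Interpretation in terms of truncation}
\label{sec-truncation}

Simpson's iteration terminates because an irreducible connection allows no gaps in the filtration \cite[Lemma 3.2]{Simpson}. In our process a gap opens when the point \eqref{path} goes off to infinity. The corresponding Fourier coefficient then factors through a constant term, so the role of irreducibility is played by cuspidality.

\medskip

\noindent
{\em Proof of Theorem \ref{truncated}.}
Take $t=\infty$ in Theorem \ref{plancherel}. Call $g$ {\em general} if $D_g$ is nonconstant on every facet of positive dimension. Failure of this for a given facet confines some $H(\gamma^{-1}g)$ to a proper affine subspace of $\ga$. Since $F$ is a number field, the Iwasawa decomposition of Haar measure shows that this happens on a null set. So almost every $g$ is general.

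Suppose first that $s=(\{x\},\theta)$ is supported at a vertex. If it is $\infty$-critical at $g$, dividing $\phi_t$ by $t$ gives
\begin{equation}
\label{semistable}
D_g(y)\leq D_g(x)\qquad\mbox{for all }y\in C(s).
\end{equation}
Equality at some $y\neq x$ would make $D_g$ constant on the facet of $y$. So $s$ is stable if $g$ is general. Conversely suppose $s$ is stable. Near $x$, the set $C(s)\cap\Bb^+$ is a finite union of closed polyhedral cones with apex $x$, so $D_g(y)-D_g(x)\leq-c|y-x|$ there for some $c>0$. Then
$$
\phi_t(y)-\phi_t(x)\leq(|x|-tc)\,|y-x| ,
$$
and $s$ is $\infty$-critical by Lemma \ref{finite}(b). Here $x\in\Bb^+$, as one sees by testing stability at $x-\epsilon\varpi_Q$. We conclude that $\Hh_s^{\infty}=\Hh_s^{\st}$. It remains to show that these vertex summands add up to $L^2_T$.

Let $s=(\sigma,\theta)$ with $\dim\sigma>0$, and let $g\in\Omega_s^{\infty}$ be general. Then $v_{\sigma}\neq 0$ and $a_{\sigma}+tv_{\sigma}\in\sigma$ for all large $t$, so some coordinate $c_Q$ of this point tends to $+\infty$. Every root of $N_Q$ is at least $c_Q$ at this point, hence $N_Q\subset U_{\sigma}^+$. By Lemma \ref{finite}(a) and (D1), $Q$ is destabilizing on all of $U_{\sigma}(\aaa)g$. For $f\in L^2_T$ it follows that
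$$
f_s(g)=\int_{[U_{\sigma}]}f_Q(ug)\overline{\psi_{\theta}(u)}\,du=0
$$
almost everywhere on $\Omega_s^{\infty}$. Thus $L^2_T$ is contained in the sum of the vertex summands.

For the other inclusion, let $s$ be supported at a vertex, let $\varphi\in\Hh_s^{\infty}$ be a test vector, and suppose $Q$ is destabilizing at $g$. The ray $\sigma':=\{c\varpi_Q,\ c>1\}$ is a facet with $U_{\sigma'}=N_Q$, so the constant term along $Q$ is the coefficient at $s':=(\sigma',0)$. If $(\Pp_s\varphi)_Q(g)\neq 0$, Lemma \ref{unfold} gives a system $s_1=(\{x_1\},\theta_1)$ which agrees with $s'$ and is $\infty$-critical at some $g_1\in N_Q(\aaa)g$. As $D_{g_1}(\varpi_Q)>0$, we can choose $x'\in\sigma'$ with $D_{g_1}(x')>D_{g_1}(x_1)$. By concavity, $D_{g_1}>D_{g_1}(x_1)$ at all other points of $[x_1,x']$. Those close to $x_1$ lie in $C(s_1)$ by Lemma \ref{unique}, contradicting \eqref{semistable}. Hence $\Pp_s\varphi\in L^2_T$.
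\eop

\medskip

In our notation, Arthur's truncation operator is
$$
\Lambda^Tf(g)=\sum_P(-1)^{d(P)}f_P(g),
$$
where $P$ runs over the parabolic subgroups, including $G$, such that every $Q\supset P$ is destabilizing at $g$, and $d(P)$ is the number of these $Q$. For $T$ sufficiently regular, Arthur shows that $\Lambda^T$ is a self-adjoint idempotent, that the constant terms of $\Lambda^Tf$ along destabilizing subgroups vanish, and that $\Lambda^Tf$ is rapidly decreasing if $f$ is an automorphic form \cite[\S 1]{Arthur2}. It clearly fixes truncated functions. So on $L^2$ it is the orthogonal projection onto $L^2_T$, and we get a formula for it without signs.

\begin{corollary}
\label{arthur}
Suppose $T$ is sufficiently regular and $f$ is an automorphic form, not necessarily square integrable. Then
$$
\Lambda^Tf(g)=\sum_{s\ \text{stable at }g}f_s(g)\quad\mbox{for almost all $g$,}
$$
and
$$
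\|\Lambda^Tf\|^2=\sum_{s\bmod G(F)}\ \int_{\Gamma_s\backslash\Omega_s^{\st}}|f_s|^2 .
$$
\end{corollary}
\begin{proof}
Start with a smooth $f$ of compact support. The first formula follows from Theorem \ref{truncated} on keeping only the vertex terms in \eqref{partial}. The theorem also gives $(\Lambda^Tf)_s=f_s$ almost everywhere on $\Omega_s^{\st}$. By (D2), for $g$ in a compact set these two identities involve only the values of $f$ on a compact set. Multiplying by cutoff functions, they extend to every smooth $f$. Now apply Theorem \ref{truncated} to $\Lambda^Tf\in L^2_T$.
\end{proof}

For $f=1$ this is the known fact that $\Lambda^T1$ is the characteristic function of the semistable locus, up to a null set. For an Eisenstein series, the left side of the second formula is the quantity appearing in the Maass-Selberg relations, which thus become sum rules for the squares of the Fourier coefficients.

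Surjectivity in Theorem \ref{truncated} says that there are no relations between the stable coefficients. A local condition turns this into a statement about cusp forms alone.

\begin{corollary}
\label{prescribe}
Let $v$ be a finite place at which $K_v$ is hyperspecial, and let $\rho$ be an irreducible cuspidal representation of the finite reductive quotient of $K_v$. Then the stable coefficients give a unitary isomorphism from the $\rho$-isotypic part of the cuspidal subspace of $L^2$ onto the $\rho$-isotypic part of $\widehat{\bigoplus}\,\Hh_s^{\st}$.
\end{corollary}
\begin{proof}
It is enough to see that any $\rho$-isotypic $f\in L^2$ is cuspidal. The function $k\mapsto f_Q(gk)$ on $K_v$ is a sum of matrix coefficients of $\rho$. It is left invariant under $K_v\cap g_v^{-1}N_Q(F_v)g_v$, which maps onto the unipotent radical of a proper parabolic subgroup of the finite group. So it is zero.
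\end{proof}

\section{The strata}
\label{sec-strata}

There are finitely many vertices of $\Bb$ modulo $G(F)$. They play the part of the Hodge types in Simpson's stratification, and divide the right side of \eqref{parseval} into finitely many groups of terms.

\subsection{Euclidean lattices}
\label{lattices}

Take $G=GL_n$ over $\qq$ and $T=0$. A point $g\in Y$ makes $V=\qq^n$ into a euclidean lattice of covolume one. If $Q$ is the stabilizer of a subspace $W$, then $D_g(\varpi_Q)$ is the Arakelov degree $\deg W=-\log{\rm covol}(W)$. A vertex $x$ is a filtration $F^{\cdot}$ of $V$ whose jumps are consecutive integers, up to a shift. The quotients $E^p=F^p/F^{p+1}$ are euclidean lattices. We have $\gu_x/\gu_x^+=\bigoplus{\rm Hom}(E^{p-1},E^p)$, so the trace pairing identifies $\theta$ with a collection of rational maps $E^p\rightarrow E^{p-1}$.

A point $y$ near $x$ is given by a further filtration $A^{\geq b}$ of $E=\bigoplus E^p$ by graded subspaces, with small real jumps. The quotient $\gu_y^+/\gu_x^+$ consists of the maps of degree one which strictly raise this filtration. So $y\in C(s)$ if and only if $\theta$ preserves each $A^{\geq b}$. Since
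$$
D_g(y)-D_g(x)=\int_{\rr}\deg(A^{\geq b})\,db ,
$$
stability means that each proper nonzero $\theta$-invariant graded subspace $A\subset E$ has negative degree. Raising the index of a single such $A$ gives the modification $A\oplus E/A$. When the index has gone up by one we reach the modified filtration of \cite[(3.1)]{Simpson}.

For $n=2$ we get back \eqref{ranktwo}. For $n=3$ there are four types. With $L,L'$ denoting lines and $W,W'$ planes, and with $\theta$ nonzero at each step, they are:
$$
\begin{array}{lll}
\mbox{filtration}&\mbox{Higgs field}&\mbox{stability}\\[2pt]
\mbox{trivial}&\theta=0&\deg L'<0,\ \deg W'<0\ \mbox{ for all }L',W'\\
L\subset V&{\rm im}\,\theta=W/L&\deg W<0<\deg L,\ \ \deg W'<\deg L\mbox{ for }W'\supset L\\
W\subset V&\ker\theta|_W=L&\deg L<0<\deg W,\ \ \deg L'<\deg W\mbox{ for }L'\subset W\\
L\subset W\subset V&\mbox{regular}&\deg L>0,\ \ \deg W>0 .
\end{array}
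$$

\subsection{Opers and the open stratum}
\label{opers}

The vertex $x=0$ contributes the integral of $|f|^2$ over the stable bundles. At the other extreme, suppose $G$ is split with center $Z$, and let $x$ be the vertex at which all simple roots equal $1$. Then $U_x=N_0$. If $\theta$ is nonzero on each simple root space, $s=(\{x\},\theta)$ is the associated-graded of an oper and $f_s$ is the Whittaker function $W_f$. Near $x$, the set $C(s)$ is the cone spanned by the $-\varpi_Q$. So $s$ is stable when $H(g)-T$ lies in the open cone ${}^+\ga$ spanned by the simple coroots, and this term of \eqref{parseval} is
$$
\int_{Z(F)N_0(\aaa)\backslash Y,\;\; H(g)-T\in{}^+\ga}|W_f(g)|^2\,dg .
$$
For a simple group of rank at least two this cone is strictly larger than the dominant chamber, so the domain is not contained in a Siegel set. The absence of Kloosterman terms for suitably supported Whittaker Poincar\'e series is familiar from the Kuznetsov formula, see for example \cite{Blomer}. Theorem \ref{truncated} completes these series to an orthogonal decomposition.

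\subsection{Fractional gradings}
\label{fractional}

Outside type $A$, the roots need not take integer values at a vertex. For $Sp_4$, with positive roots $e_1\pm e_2$, $2e_1$, $2e_2$, the dominant vertices are
$$
(0,0),\quad(\tfrac12,0),\quad(\tfrac12,\tfrac12),\quad(1,0),\quad(\tfrac32,\tfrac12).
$$
At the second one, $U_x$ is the center of a Heisenberg group and $f_s$ is a Fourier-Jacobi coefficient. The third gives the ordinary Fourier coefficients indexed by binary quadratic forms. At the last two, $U_x^+$ contains the root group of $2e_1$, so they contribute nothing for a holomorphic Siegel cusp form. The norm of such a form is therefore shared among its values on the stable locus, its Fourier-Jacobi coefficients, and its ordinary Fourier coefficients.

\section{The energy of the Higgs field}
\label{sec-energy}

The operator $\Lambda^T$ creates discontinuities, so it doesn't commute with differentiation. The maps $f\mapsto f_s$ do commute with it, and the regions $\Omega_s^t$ don't depend on $f$. So the Plancherel formula can be applied to the derivatives of $f$.

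Choose a euclidean norm on the Lie algebra of $G(F\otimes_{\qq}\rr)\cap Y$, with orthonormal basis $X_i$ acting by right differentiation, and put
$$
\|\nabla^kf\|^2:=\sum_{i_1,\ldots,i_k}\|X_{i_1}\cdots X_{i_k}f\|^2 .
$$
For a system $(\sigma,\theta)$, let $\|\theta\|_g$ be the norm of the real linear form
$$
X\mapsto\frac{1}{2\pi i}\,d\psi_{\theta}({\rm Ad}(g_{\infty})X)\qquad\mbox{on }{\rm Ad}(g_{\infty})^{-1}(\gu_{\sigma}\otimes_{\qq}\rr).
$$
In \S \ref{lattices}, with the standard choices, this is the Hilbert-Schmidt norm of $\theta$ on the euclidean space $E\otimes\rr$. Its square is the arithmetic counterpart of Hitchin's energy function.

\begin{theorem}
\label{energy}
Suppose $f$ is smooth, with square integrable derivatives up to order $k$. Then for any $0\leq t\leq\infty$,
$$
\sum_{s\bmod G(F)}\ \int_{\Gamma_s\backslash\Omega_s^t}\big(2\pi\|\theta\|_g\big)^{2k}\,|f_s(g)|^2\,dg\;\leq\;\|\nabla^kf\|^2 .
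$$
\end{theorem}
\begin{proof}
Fix $s$ and $g$ with $\theta\neq 0$, and let $X$ be a unit vector at which the linear form takes the value $\|\theta\|_g$. Left equivariance of $f_s$ gives $f_s(g\exp rX)=e^{2\pi ir\|\theta\|_g}f_s(g)$ for $r\in\rr$. Differentiate $k$ times and apply Cauchy-Schwarz:
$$
\big(2\pi\|\theta\|_g\big)^{2k}|f_s(g)|^2=|X^kf_s(g)|^2\leq\sum_{i_1,\ldots,i_k}|(X_{i_1}\cdots X_{i_k}f)_s(g)|^2 .
$$
Now integrate, sum over $s$, and use Theorem \ref{plancherel}(2) for each derivative.
\end{proof}

\begin{corollary}
\label{sturm}
Let $f$ be a cusp form with $\|f\|=1$ and $\|\nabla f\|^2=\lambda$, for example a Maass form of Laplace eigenvalue $\lambda$. For any $R>0$, the stable systems with $2\pi\|\theta\|_g\leq R$ contribute at least $1-\lambda/R^2$ to \eqref{parseval}.
\end{corollary}
\begin{proof}
Apply Chebyshev's inequality to Theorem \ref{energy} with $k=1$ and $t=\infty$.
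\end{proof}

No constant here depends on $G$, on $F$, or on the level. For $GL_n$ over $\qq$ at level one, with the standard $\psi$, the systems left over form a bounded family. Indeed $f_s(g)\neq 0$ forces $\theta$ to preserve the lattice $E$. If two consecutive Harder-Narasimhan slopes of $E$ differed by more than $\log\|\theta\|_g$, the corresponding graded sublattice would be $\theta$-invariant and of positive degree. So the slopes are bounded, and Mahler's criterion applies. Corollary \ref{sturm} is thus a quantitative form of the principle that a cusp form is determined by its first Fourier coefficients.

Our decomposition respects $K$ and the differential operators in the above sense, but it is not preserved by the Hecke operators, and we have not described how they act on it. A normalized eigenform does define, by \eqref{parseval}, a probability measure on the stable systems of Hodge bundles.

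\begin{question}
As the eigenvalue or the level of a Hecke eigenform grows, how is this measure distributed among the Hodge types, and within each of them?
\end{question}

\end{document}
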